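\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\e}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}

\newtheorem{theorem}{\bf Theorem}
\newtheorem{lemma}{\bf Lemma}
\newtheorem{proposition}{\bf Proposition}
\newtheorem{remark}{\bf Remark}

\begin{document}

\title{The free energy is concave in the covariance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the quenched free energy of a stationary Gaussian Hamiltonian is a concave function of its covariance. The inequality is exact in finite volume and covers mean-field spin glasses, the Edwards--Anderson model on any graph, and directed polymers with Gaussian steps. For an arbitrary Gaussian Hamiltonian on a finite set, we obtain a Legendre formula that maximizes over the law of one replica and minimizes over the law of two. We deduce that the squared expected maximum of a stationary Gaussian process is superadditive, and that the Sherrington--Kirkpatrick model has the largest free energy among Ising models with independent centered Gaussian pair couplings of a given total variance.
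\end{abstract}

\section{Introduction and Main results}

The mixed $p$-spin model is the centered Gaussian process $H_N$ on $\Sigma_N=\{-1,+1\}^N$ with
$$
\e H_N(\sigma^1)H_N(\sigma^2)=N\xi(R_{1,2}),\qquad \xi(s)=\sum_{p\geq2}c_p^2s^p,\qquad R_{1,2}=\frac{\sigma^1\cdot\sigma^2}{N},
$$
where $\sum_p2^pc_p^2<\infty$. The case $\xi(s)=\beta^2s^2/2$ is the Sherrington--Kirkpatrick (SK) model. Parisi \cite{Pa} predicted, and the works of Guerra \cite{G}, Talagrand \cite{T06} and Panchenko \cite{P} established, that the limit
\begin{align}\label{parisi}
\cP(\xi)=\lim_{N\to\infty}\frac1N\e\log\sum_{\sigma}\exp H_N(\sigma)
\end{align}
exists and is given by a minimization over the distribution of the overlap.

The Gibbs variational principle is a maximization, so this minimum calls for an explanation. Guerra proposed one: the free energy should be concave in the squared inverse temperature $\gamma=\beta^2$, and hence the lower envelope of its tangents. Auffinger and Chen \cite{AC} proved this for the limit \eqref{parisi}. They obtained the Legendre formula
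\begin{align}\label{AC}
\cP(\gamma\xi)=\min_\alpha\Bigl(\hat\Gamma(\alpha)+\frac\gamma2\int_0^1\bigl(\xi(1)-\xi(s)\bigr)\alpha(ds)\Bigr),
\end{align}
where $\alpha$ is a probability measure on $[0,1]$ and $\hat\Gamma$ is convex and does not depend on $\gamma$. Their proof is an analysis of the Parisi PDE for a single spin. Ho \cite{Ho1} and Chen, Issa and Mourrat \cite{CIM} recently showed that the solution of this PDE is concave in its whole diffusion profile, and \cite{CIM} used this to find the free energy of non-convex multi-species models. Non-convex vector models are treated in \cite{Ho2,CHI,C}. All of these works concern mean-field models.

We show here that concavity requires neither a mean-field interaction nor a thermodynamic limit, and that it holds in every direction of the covariance. By a \emph{stationary model} we mean a space $S$, a Borel probability measure $\mu$ on it, and a group acting on it, of one of two kinds:
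\begin{itemize}
\item[(A)] $S$ is a compact metric space, for instance a finite set, and the group acts transitively by homeomorphisms that preserve $\mu$;
\item[(B)] $S=\R^m$, $\mu$ is a nondegenerate Gaussian measure, and the group consists of all translations.
\end{itemize}
Let $\cK$ be the convex cone of continuous covariance kernels on $S$ that are invariant under the group. For $K\in\cK$, let $X$ be a measurable centered Gaussian process with covariance $K$ and set
$$
F(K)=\e\log\int_Se^{X(x)}\mu(dx).
$$

\begin{theorem}\label{thm1}
In every stationary model, $F$ is concave on $\cK$.
\end{theorem}

The basic example of kind (A) is $\Sigma_N$ with the group of spin flips. It admits all Hamiltonians
\begin{align}\label{ising}
X(\sigma)=\sum_{A\subseteq\{1,\ldots,N\}}\sqrt{t_A}\,g_A\sigma_A,\qquad \sigma_A=\prod_{i\in A}\sigma_i,
\end{align}
with i.i.d.\ standard Gaussian $g_A$, and Theorem \ref{thm1} says that the free energy is jointly concave in the variances $t=(t_A)$. This includes the mixed $p$-spin and multi-species models at every $N$, and the Edwards--Anderson (EA) model on every finite graph, with or without centered Gaussian fields. Spherical models are also of kind (A), as are mean-field models at fixed magnetization, on which permutations of the sites act transitively.

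Kind (B) includes directed polymers in any dimension $d$. There $\mu$ is the law of a random walk $(x_1,\ldots,x_N)$ with Gaussian steps, and $X(x)=\sum_kV_k(x_k)$ for i.i.d.\ stationary Gaussian fields $V_k$ on $\R^d$. Replacing the walk by a discrete Gaussian free field gives the elastic manifold.

Without symmetry the free energy need not be concave; see Section 2. Our second result shows that concavity is restored once the law of one replica is held fixed. Let $S$ be any finite set with at least two points, $K$ any covariance matrix on $S$, and $h\in\R^S$. Write
$$
F(K,h)=\e\log\sum_{x\in S}e^{X(x)+h(x)},\qquad D_K(x,y)=K(x,x)+K(y,y)-2K(x,y),
$$
and let $G$ be the Gibbs measure proportional to $e^{X+h}$. Denote by $\mathcal M$ the probability measures on $S$ with full support. For $\mu\in\mathcal M$, denote by $\Pi(\mu)$ the symmetric probability measures on $S^2$ with marginals $\mu$. Define
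\begin{align*}
\Psi(\mu,K)&=\inf_{a\in\R^S}\Bigl(F(K,a)-\int a\,d\mu\Bigr),\\
\Gamma(\rho)&=\sup_K\Bigl(\Psi(\mu,K)-\frac14\int D_K\,d\rho\Bigr),\qquad\rho\in\Pi(\mu),
\end{align*}
where the supremum is over all covariance matrices. The functional $\Gamma$ may be infinite. It is convex on each $\Pi(\mu)$ and depends only on the set $S$.

\begin{theorem}[Legendre structure]\label{thm2}
For each $\mu\in\mathcal M$, the function $\Psi(\mu,\cdot)$ is concave on the cone of all covariance matrices. For all $K$ and $h$,
\begin{align}\label{legendre}
F(K,h)=\max_{\mu\in\mathcal M}\ \min_{\rho\in\Pi(\mu)}\Bigl(\Gamma(\rho)+\int h\,d\mu+\frac14\int D_K\,d\rho\Bigr).
\end{align}
The maximum is attained only at $\mu=\e G$, and for this $\mu$ the minimum is attained at $\rho=\e G^{\otimes2}$. If $K$ is positive definite, this minimizer is unique. Among pairs $(K,h)$ with $K$ positive definite, $\e G^{\otimes2}$ determines $D_K$, and determines $h$ up to an additive constant.
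\end{theorem}

When $K=0$, $\Psi$ is the Shannon entropy and \eqref{legendre} is the Gibbs variational principle. In a stationary model with $h=0$, the optimal $\mu$ is uniform and only the minimum remains. For the mixed $p$-spin model, the last term of \eqref{legendre} equals $\frac N2\int(\xi(1)-\xi(R_{1,2}))d\rho$, which is the bilinear term of \eqref{AC}. Thus the entropic maximum and a minimum of Parisi type are two parts of one finite-volume formula.

Concavity also survives the recursion of replica symmetry breaking. Take a stationary model with $S$ finite, numbers $0<m_1\leq\cdots\leq m_k\leq1$, and independent centered Gaussian vectors $X_0,\ldots,X_k$ with covariances $K_0,\ldots,K_k\in\cK$. For $y\in\R^S$ and $1\leq\ell\leq k$, set
\begin{align}\label{recursion}
\Lambda_{k+1}(y)=\Lambda(y):=\log\sum_{x\in S}e^{y(x)},\qquad \Lambda_\ell(y)=\frac1{m_\ell}\log\e\exp m_\ell\Lambda_{\ell+1}(y+X_\ell).
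\end{align}

\begin{theorem}\label{thm3}
The quantity $\e\Lambda_1(X_0)$ is jointly concave in $(K_0,\ldots,K_k)$.
\end{theorem}

The concavity theorems for the Parisi PDE in \cite{AC,Ho1,CIM} correspond to $S=\{-1,+1\}$, after the usual approximation by step functions. Theorem \ref{thm3} applies equally to the interacting $N$-spin systems of Guerra's interpolation, and to $m^{-1}\log\e Z^m$ for the partition function $Z$ and $0<m\leq 1$.

We now give three consequences of Theorem \ref{thm1}. The first is an inequality for Gaussian suprema.

\begin{proposition}\label{prop1}
In a model of kind {\rm(A)}, let $X,X'$ be independent centered Gaussian processes with continuous paths and covariances in $\cK$. Then
$$
\bigl(\e\max(X+X')\bigr)^2\geq(\e\max X)^2+(\e\max X')^2.
$$
\end{proposition}

Equality holds when the covariances are proportional. For random Fourier series, inequalities of this type with a multiplicative constant are classical and come from the Dudley--Fernique theorem; see \cite{MP}.

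The second consequence compares an arbitrary geometry with mean field. Consider \eqref{ising} with $t_A=0$ for $|A|<2$, and put
$$
P(t)=\frac1N\e\log\sum_\sigma e^{X(\sigma)},\qquad \xi_t(s)=\frac1N\sum_At_As^{|A|}.
$$
Let $\bar t_A$ be the average of $t_B$ over all $B$ with $|B|=|A|$. Let $P_*=\lim_{\beta\to\infty}\beta^{-1}\cP(\beta^2s^2/2)\approx0.763$ be the SK ground state energy.

\begin{proposition}\label{prop2}
For all $N$ and $t$, we have $P(t)\leq P(\bar t)\leq\cP(\xi_t)$. In particular, for every simple graph with $N$ vertices and edge set $E$,
\begin{align}\label{graph}
\e\max_\sigma\sum_{ij\in E}g_{ij}\sigma_i\sigma_j\leq P_*\sqrt{2N|E|}.
\end{align}
Moreover, for $L\geq3$, the free energy per spin of the EA model on $(\mathbb Z/L\mathbb Z)^d$ with variance $\beta^2/(2d)$ on each edge is nondecreasing in $d$.
\end{proposition}

Complete graphs show that the constant in \eqref{graph} is optimal. The third consequence extends two conclusions of \cite{AC}, the monotonicity of the overlap and the absence of a first order transition.

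\begin{proposition}\label{prop3}
Consider stationary models with kernels $K_N$ such that $K_N(x,x)=N$. Let
$$
p_N(\beta)=\frac1NF(\beta^2K_N),\qquad q_N(\beta)=\frac1N\e\la K_N(x,y)\ra_\beta,
$$
where $x,y$ are independent samples from the Gibbs measure at inverse temperature $\beta$. For every $N$, $q_N$ is nondecreasing and $p_N'$ is $1$-Lipschitz on $[0,\infty)$. If $p_N\to p$ pointwise, then $p$ is differentiable, $p'$ is $1$-Lipschitz, and $q_N(\beta)\to1-p'(\beta)/\beta$ for every $\beta>0$.
\end{proposition}

For example, $\e\la R_{1,2}^2\ra_\beta$ is nondecreasing in the SK model of any size. The limiting free energy of the polymers above is differentiable at every temperature and in every dimension. Such differentiability is a hypothesis in the localization theorems of Bates and Chatterjee \cite{BC}. For \eqref{ising}, we have $\partial_{t_A}F=(1-\e\la\sigma_A\ra^2)/2$, so Theorem \ref{thm1} gives the stronger fact that
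$$
\text{the matrix }\bigl(\partial_{t_B}\e\la\sigma_A\ra^2\bigr)_{A,B}\text{ is positive semidefinite.}
$$
This is a substitute for the second Griffiths inequality, whose entrywise form fails for spin glasses in general \cite{CUV}. We do not prove that the whole overlap distribution is stochastically monotone in $\beta$.

The main tool is a Poincar\'e inequality for vector-valued functions of the disorder, in which length is measured by the Gibbs variance. Its proof uses H\"ormander's duality method, as in Cordero-Erausquin's matrix version \cite{CE} of the Brascamp--Lieb inequality \cite{BL}. The curvature of our matrix weight turns out to be a square, a real counterpart of the Nakano semipositivity of the tangent bundle of projective space. The inequality was suggested by the stability of flat partitions of Gaussian space, proved by Milman and Xu \cite{MX}. The scalar Brascamp--Lieb inequality was used for spin glasses by Aronow and Lopatto \cite{AL} and Ho \cite{Ho2}; see Remark \ref{rmk}. The functional $\Psi$ is an entropic transport cost, whose zero-temperature form goes back to Fernique; see \cite{vH}. The idea of first constraining the spins and then optimizing over the constraint is also used for mean-field limits, for instance in \cite{C}.

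Section 2 illustrates the mechanism on two states. In Section 3, we prove the Poincar\'e inequality and use it to bound the second derivative of $\Psi$. Section 4 contains three approximation lemmas, and Section 5 completes the proofs.

\section{The Legendre formulation for two states}

Let $S=\{0,1\}$, $X(0)=h(0)=0$, $X(1)=\sqrt t\,z$ with $z$ standard Gaussian, and $h(1)=b$. The free energy is $f(t,b)=\e\lambda(b+\sqrt t\,z)$, where $\lambda(b)=\log(1+e^b)$. With $v=\lambda''(b)\in(0,1/4]$, we have
$$
\lambda'''(b)^2=v^2(1-4v),\qquad\lambda''''(b)=v(1-6v).
$$
Since $\partial_tf=\partial_{bb}f/2$, it follows that $\partial_{tt}f(0,b)=v(1-6v)/4$. This is positive for large $|b|$, so concavity fails in a fixed field.

Now let $b$ vary with $t$ so that the averaged Gibbs weight $\partial_bf$ stays constant. The second derivative of $\Psi$ at $t=0$ is
$$
\partial_{tt}f-\frac{(\partial_{tb}f)^2}{\partial_{bb}f}=\frac{v(1-6v)-v(1-4v)}4=-\frac{v^2}2.
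$$
The convexity was therefore caused entirely by the motion of $\e G$. The next section proves this for all $S$ and $K$.

\section{Second derivative of the free energy in the covariance}

In this section $S$ is finite. Let $g=(g_1,\ldots,g_n)$ have independent coordinates with densities $e^{-\omega_i}$, where each $\omega_i:\R\to\R$ is smooth and convex. Fix $a,v_1,\ldots,v_n\in\R^S$ and write $v(x)=(v_1(x),\ldots,v_n(x))$. Let $\la\cdot\ra$ be the average over independent samples $x,y$ from the Gibbs measure proportional to $\exp(g\cdot v(x)+a(x))$. For $f,u\in\R^S$, set
$$
\bar f=f-\la f\ra,\qquad[f,u]=\la\bar f\bar u\ra.
$$
For each $g$, this is an inner product on $\R^S/\R\mathbf 1$. Let $\cH$ be the Hilbert space of measurable maps $f:\R^n\to\R^S/\R\mathbf 1$ with
$$
(f,u)=\e[f,u],\qquad\|f\|^2=(f,f)<\infty.
$$
We call an element of $\cH$ \emph{deterministic} if it does not depend on $g$.

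Write $\partial_i$ for the derivative in $g_i$. For smooth $f,u$, we have $\partial_i\la f\ra=\la\partial_if\ra+[f,v_i]$, and hence
$$
\partial_i[f,u]=[\partial_if,u]+[f,\partial_iu]+[f,\bar v_i\bar u].
$$
If $f$ or $u$ has compact support, integration by parts gives
\begin{align}\label{adjoint}
(\partial_if,u)=(f,\delta_iu),\qquad\delta_iu:=\omega_i'(g_i)u-\partial_iu-\bar v_i\bar u.
\end{align}
Set $L=\sum_i\delta_i\partial_i$. For $u=(u_1,\ldots,u_n)\in(\R^S)^n$, define the nonnegative quadratic form
$$
\cQ(u)=\frac12\Bigl\la\bigl(\bar u(x)\cdot\bar v(y)+\bar u(y)\cdot\bar v(x)\bigr)^2\Bigr\ra.
$$

\begin{lemma}\label{bochner}
If $\varphi\in\cH$ is smooth with compact support, then
$$
\|L\varphi\|^2=\sum_{i,j}\|\partial_i\partial_j\varphi\|^2+\sum_i\e\,\omega_i''(g_i)[\partial_i\varphi,\partial_i\varphi]+\e\cQ(\nabla\varphi).
$$
\end{lemma}

\begin{proof}
Since $\partial_j\bar v_i=-[v_i,v_j]$ and $\partial_j\bar f=\overline{\partial_jf}-[f,v_j]$, we have
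$$
\partial_j\delta_if-\delta_i\partial_jf=1_{\{i=j\}}\omega_i''(g_i)f+[v_i,v_j]\bar f+[f,v_j]\bar v_i.
$$
Put $u_i=\partial_i\varphi$. Using this identity and \eqref{adjoint} twice,
\begin{align*}
\|L\varphi\|^2=\sum_{i,j}(\partial_j\delta_iu_i,u_j)
&=\sum_{i,j}(\partial_ju_i,\partial_iu_j)+\sum_i\e\,\omega_i''(g_i)[u_i,u_i]\\
&\quad+\e\sum_{i,j}\bigl([v_i,v_j][u_i,u_j]+[u_i,v_j][v_i,u_j]\bigr).
\end{align*}
In the first sum, $\partial_ju_i=\partial_iu_j=\partial_i\partial_j\varphi$. By the independence of $x$ and $y$, the last sum equals
$$
\bigl\la(\bar u(x)\cdot\bar v(y))^2\bigr\ra+\bigl\la(\bar u(x)\cdot\bar v(y))(\bar u(y)\cdot\bar v(x))\bigr\ra=\cQ(u).\qedhere
$$
\end{proof}

\begin{proposition}\label{poincare}
Suppose that $g_1,\ldots,g_r$ are standard Gaussian. Let $f\in\cH$ be smooth, depend only on these coordinates, and satisfy $\partial_if\in\cH$ for all $i$. Then
\begin{align}\label{poin}
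\min_{b\ \mathrm{deterministic}}\|f-b\|^2\leq\sum_{i\leq r}\|\partial_if\|^2.
\end{align}
If $r=n$, one may subtract $\e\cQ(\nabla f)/(1+c)$ from the right-hand side, where $c=2\max_x|v(x)|^2$.
\end{proposition}

\begin{proof}
Let $\mathcal R$ be the space of all $L\varphi$ with $\varphi$ smooth and compactly supported. We first show that $\mathcal R^\perp$ is the space of deterministic elements. These lie in $\mathcal R^\perp$ by \eqref{adjoint}. Conversely, let $\psi\in\mathcal R^\perp$. In a fixed basis of $\R^S/\R\mathbf 1$, we can write $(f,u)=\int f^TAu\,dg$, where $A(g)$ is smooth and positive definite. Then $L\varphi=-A^{-1}\sum_i\partial_i(A\partial_i\varphi)$. Hence $\psi$ is locally square integrable and satisfies
$$
\Delta\psi=-\sum_iA^{-1}(\partial_iA)\partial_i\psi
$$
in the sense of distributions. Repeated use of interior regularity for the Laplacian shows that $\psi$ is smooth. For a smooth scalar function $\chi$ with compact support,
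$$
0=(\psi,L(\chi^2\psi))=\sum_i\|\chi\partial_i\psi\|^2+2\sum_i(\chi\partial_i\psi,\psi\partial_i\chi),
$$
so that $\sum_i\|\chi\partial_i\psi\|^2\leq4\sup|\nabla\chi|^2\|\psi\|^2$. Letting $\chi\uparrow1$ with $\sup|\nabla\chi|\to0$ shows that $\psi$ is deterministic.

The left-hand side of \eqref{poin} is therefore the squared norm of the projection of $f$ on the closure of $\mathcal R$. It equals
$$
\sup_\varphi\bigl(2(f,L\varphi)-\|L\varphi\|^2\bigr).
$$
Put $w=\nabla f$ and $u=\nabla\varphi$. We have $(f,L\varphi)=\sum_{i\leq r}(w_i,u_i)$. Also $\omega_i''=1$ for $i\leq r$ and $\omega_i''\geq0$ for $i>r$. Lemma \ref{bochner} gives
$$
2(f,L\varphi)-\|L\varphi\|^2\leq\sum_{i\leq r}\|w_i\|^2-\sum_{i\leq r}\|w_i-u_i\|^2-\e\cQ(u),
$$
which proves \eqref{poin}. Finally, $\cQ(u)\leq2\la|\bar u|^2\ra\la|\bar v|^2\ra\leq c\la|\bar u|^2\ra$ for every $u$. The triangle inequality for $\cQ^{1/2}$ and the Cauchy--Schwarz inequality then yield
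$$
\cQ(w)\leq(1+c)\bigl(\la|\bar w-\bar u|^2\ra+\cQ(u)\bigr).
$$
This gives the improvement when $r=n$.
\end{proof}

For the proof of Theorem \ref{thm3}, we allow an additional random field $\eta\in\R^S$, independent of $X$. We assume that $\eta$ is a finite linear combination of fixed vectors, whose coefficients are independent, centered, and have positive smooth log-concave densities. Set
$$
F_\eta(K,a)=\e\Lambda(X+\eta+a),\qquad\Psi_\eta(\mu,K)=\inf_a\Bigl(F_\eta(K,a)-\int a\,d\mu\Bigr).
$$
The case $\eta=0$ gives $F$ and $\Psi$. The gradient of $\Lambda$ is the Gibbs measure $G$, its Hessian is the form $[\cdot,\cdot]$, and all its derivatives of positive order are bounded. Along any segment $K+tV$ of covariance matrices, Gaussian interpolation gives
\begin{align}\label{first}
\frac d{dt}F_\eta(K+tV,a)=\frac12\sum_{x,y}V(x,y)\,\e\,\partial_{xy}\Lambda=\frac14\e\la D_V(x,y)\ra.
\end{align}
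Thus $F_\eta$ depends on $K$ only through $D_K$, and
\begin{align}\label{lip}
|F_\eta(K,a)-F_\eta(K',a)|\leq\max_{x,y}|K(x,y)-K'(x,y)|.
\end{align}

\begin{proposition}\label{second}
Let $\mu\in\mathcal M$. The infimum defining $\Psi_\eta(\mu,K)$ is attained at a vector $a$ that is unique modulo constants and is characterized by $\e G=\mu$. The function $\Psi_\eta(\mu,\cdot)$ is concave, and it is smooth on positive definite matrices. If $\eta=0$, $K$ is positive definite and $V$ is symmetric, then
\begin{align}\label{strict}
\frac{d^2}{dt^2}\Psi(\mu,K+tV)\Big|_{t=0}\leq-\frac{\e\la\bar V(x,y)^2\ra}{2+4\max_xK(x,x)}.
\end{align}
Here the Gibbs measure is the one with the optimal $a$, and $\bar V$ is obtained by centering $V$ in each variable with respect to this measure.
\end{proposition}

\begin{proof}
On $\R^S/\R\mathbf 1$, the function $a\mapsto F_\eta(K,a)-\int a\,d\mu$ has gradient $\e G-\mu$ and a positive definite Hessian. It is coercive, since it is at least $\max a-\int a\,d\mu$. This proves the first assertion. Smoothness follows from the implicit function theorem. By \eqref{lip}, $\Psi_\eta(\mu,\cdot)$ is continuous, so it is enough to check concavity at positive definite matrices.

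Fix such a $K$, the optimal $a$, and a symmetric matrix $V$. Let $r=|S|$, let $g'=(g_1,\ldots,g_r)$ be standard Gaussian, and set
$$
X=K^{1/2}g',\qquad Y=VK^{-1/2}g'.
$$
Then $\e Y(x)X(y)=V(x,y)$. Taking the coefficients of $\eta$ as $g_{r+1},\ldots,g_n$ puts us in the setting of Proposition \ref{poincare}, with $X+\eta=g\cdot v$ and $Y\in\cH$.

Let $\Phi(t,a)=F_\eta(K+tV,a)$ and $b\in\R^S$. The first equality in \eqref{first} remains true with any derivative of $\Lambda$ in place of $\Lambda$. Hence, at $t=0$, Gaussian integration by parts in $Y$ gives
\begin{align*}
\|b\|^2&=\sum_{x,y}b(x)b(y)\,\e\,\partial_{xy}\Lambda=\nabla_a^2\Phi(b,b),\\
(Y,b)&=\sum_{x,x',y}V(x,x')b(y)\,\e\,\partial_{xx'y}\Lambda=2\,\partial_t\nabla_a\Phi\cdot b,\\
\|Y\|^2&=\sum_{x,y}\e[Y(x)Y(y)]\,\e\,\partial_{xy}\Lambda+\sum_{x,x',y,y'}V(x,x')V(y,y')\,\e\,\partial_{xx'yy'}\Lambda\\
&=\sum_{i\leq r}\|\partial_iY\|^2+4\,\partial_t^2\Phi.
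\end{align*}
The function $t\mapsto\Phi(t,a-tb/2)-\int(a-tb/2)\,d\mu$ lies above $\Psi_\eta(\mu,K+tV)$ and agrees with it at $t=0$. Comparing second derivatives, we get
\begin{align}\label{key}
\frac{d^2}{dt^2}\Psi_\eta(\mu,K+tV)\Big|_{t=0}\leq\frac14\Bigl(\|Y-b\|^2-\sum_{i\leq r}\|\partial_iY\|^2\Bigr).
\end{align}
By Proposition \ref{poincare}, the minimum over $b$ is nonpositive. This proves concavity.

If $\eta=0$, then $r=n$, $|v(x)|^2=K(x,x)$, and $w=\nabla Y$ satisfies $w(x)\cdot v(y)=V(x,y)$. Therefore $\bar w(x)\cdot\bar v(y)=\bar V(x,y)$ and $\cQ(w)=2\la\bar V(x,y)^2\ra$. The second part of Proposition \ref{poincare} now gives \eqref{strict}.
\end{proof}

\begin{remark}\label{rmk}\rm
In a finite stationary model, the single direction $V=K$ has a shorter proof, based on an observation used in \cite{AL}. Given the Gibbs sample $x$, the density of $g$ is proportional to $\exp(-|g|^2/2+f)$, where $f=\log G(x)$ is concave in $g$. By symmetry, the conditional law of $f$ does not depend on $x$. The Brascamp--Lieb inequality then gives
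$$
\|X\|^2\leq\mathrm{Var}(f)\leq\e\la|\bar v|^2\ra=\sum_i\|\partial_iX\|^2,
$$
which is what \eqref{key} requires. This argument uses that $\la v\ra$ is a gradient in $g$. For general $V$, $\la w\ra$ need not be a gradient, which is why we use a matrix weight.
\end{remark}

\section{Some Auxiliary Lemmas}

The first two lemmas allow us to leave finite sets.

\begin{lemma}\label{approx}
In a stationary model, every $K\in\cK$ is a bounded pointwise limit of kernels in $\cK$ of the form $v(x)\cdot v(y)$, with $v$ a bounded continuous map into a finite-dimensional space. Moreover, $F$ is continuous under bounded pointwise convergence.
\end{lemma}

\begin{proof}
In case (A), transitivity implies that $\mu$ has full support. By Mercer's theorem, the eigenfunction expansion of $K$ converges uniformly. Its truncation to the eigenvalues above $\varepsilon>0$ is invariant, because the group acts orthogonally on each eigenspace. In case (B), Bochner's theorem gives $K(x,y)=\int\cos(k\cdot(x-y))\,\pi(dk)$ for a finite measure $\pi$. We approximate $\pi$ weakly by finitely supported measures of the same mass.

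For continuity, suppose that $K(x,x)\leq\kappa$. Let $Z=\int e^Xd\mu$ and $Z_M=M^{-1}\sum_{j\leq M}e^{X(x_j)}$, where the $x_j$ are i.i.d.\ from $\mu$ and independent of $X$. Then $\e(Z-Z_M)^2\leq e^{2\kappa}/M$. By Jensen's inequality, $\e Z^{-2}$ and $\e Z_M^{-2}$ are at most $e^{2\kappa}$. Thus
$$
\e|\log Z-\log Z_M|\leq\e|Z-Z_M|(Z^{-1}+Z_M^{-1})\leq2e^{2\kappa}M^{-1/2}.
$$
For fixed $M$, $\e\log Z_M$ is continuous in $K$ by \eqref{lip} and dominated convergence.
\end{proof}

\begin{lemma}\label{mix}
Let $(S,\nu)$ be a probability space, and let $\lambda_0,\lambda_1\geq0$ sum to one. For $j=0,1$, let $H_j(x)=g^j\cdot v^j(x)$, where $g^j$ is standard Gaussian in $\R^{n}$ and $v^j\in L^2(\nu;\R^{n})$. Let $r_j\geq0$ be a measurable random function on $S$, defined jointly with $g^j$, such that
\begin{align}\label{marginal}
\int r_j\,d\nu=1\ \text{ almost surely},\qquad\e r_j(x)=1\ \text{ for $\nu$-almost every }x.
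\end{align}
Let $H=\sqrt{\lambda_0}H_0'+\sqrt{\lambda_1}H_1'$ for independent copies $H_0',H_1'$ of $H_0,H_1$. Then for every $a\in L^1(\nu)$,
\begin{align}\label{mixeq}
\e\log\int e^{H+a}d\nu-\int a\,d\nu\geq\sum_{j=0,1}\lambda_j\,\e\int(H_j-\log r_j)r_j\,d\nu.
\end{align}
\end{lemma}

\begin{proof}
Take a finite partition of $S$ into cells $A$ of mass $\mu(A):=\nu(A)>0$, and use a tilde for averages over cells. If $\tilde K_j$ is the covariance of $\tilde H_j$, then $\tilde H$ has covariance $\tilde K=\lambda_0\tilde K_0+\lambda_1\tilde K_1$. By Jensen's inequality on each cell and Proposition \ref{second}, the left-hand side of \eqref{mixeq} is at least
$$
F(\tilde K,\tilde a+\log\mu)-\int\tilde a\,d\mu\geq\sum_{j}\lambda_j\Bigl(\Psi(\mu,\tilde K_j)+\sum_A\mu(A)\log\mu(A)\Bigr).
$$
The random probability vector $p_j(A)=\int_Ar_j\,d\nu$ has mean $\mu$. Apply the inequality $\Lambda(y)\geq\sum_Ap_j(A)(y(A)-\log p_j(A))$ in the definition of $\Psi$, and then Jensen's inequality on each cell. This gives
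\begin{align*}
\Psi(\mu,\tilde K_j)+\sum_A\mu(A)\log\mu(A)&\geq\e\sum_Ap_j(A)\Bigl(\tilde H_j(A)-\log\frac{p_j(A)}{\mu(A)}\Bigr)\\
&\geq\e\int(\tilde H_j-\log r_j)r_j\,d\nu.
\end{align*}
Finally, by the Cauchy--Schwarz inequality and both parts of \eqref{marginal},
$$
\e\int|\tilde H_j-H_j|\,r_j\,d\nu\leq\sqrt n\,\|\tilde v^j-v^j\|_{L^2(\nu)}.
$$
A suitable partition makes this arbitrarily small for both values of $j$.
\end{proof}

The last lemma realizes \eqref{recursion} as a limit of ordinary free energies. It is a finite version of the usual representation by Ruelle cascades. Assume that $0<m_1<\cdots<m_k<m_{k+1}:=1$. For a leaf $\alpha\in\{1,\ldots,M\}^k$, let $\alpha|\ell$ be its first $\ell$ coordinates. Attach to each vertex $\alpha|\ell$ a copy $X_\ell^{\alpha|\ell}$ of $X_\ell$ and a logistic variable $\tau_{\alpha|\ell}$, all independent. Here logistic means $\mathbb P(\tau>s)=(1+e^s)^{-1}$. Put
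\begin{align}\label{tree}
X(x,\alpha)=X_0(x)+\sum_{\ell=1}^kX_\ell^{\alpha|\ell}(x),\qquad\eta(x,\alpha)=\sum_{\ell=1}^k\frac{\tau_{\alpha|\ell}}{m_\ell}.
\end{align}

\begin{lemma}\label{cascade}
As $M\to\infty$,
$$
\e\log\sum_{x,\alpha}e^{X(x,\alpha)+\eta(x,\alpha)}-\e\log\sum_{x,\alpha}e^{\eta(x,\alpha)}\longrightarrow\e\Lambda_1(X_0)-\log|S|.
$$
\end{lemma}

\begin{proof}
Set $Z_{k+1}(y)=e^{\Lambda(y)}$ and
$$
Z_\ell(y)=M^{-1/m_\ell}\sum_{j\leq M}e^{\tau_j/m_\ell}Z_{\ell+1}^j(y+X_\ell^j),
$$
where $j$ labels independent copies. We claim that $e^{-\Lambda_\ell(y)}Z_\ell(y)$ converges in law to a positive variable $\zeta_\ell$, whose law depends only on $m_\ell,\ldots,m_k$. We also claim that each of its moments of order in $(0,m_\ell)$ is bounded uniformly in $M$ and $y$. For $\ell=k+1$, both claims hold with $\zeta_{k+1}=1$.

Assume them for $\ell+1$, and put $m=m_\ell$ and $W=e^{-\Lambda_\ell(y)}Z_{\ell+1}(y+X_\ell)$. Then $W$ converges in law, and $\e W^m\leq C$ uniformly in $M,y$ by \eqref{recursion}. Since $m<m_{\ell+1}$ and $\Lambda_{\ell+1}$ is Lipschitz, $W^m$ is uniformly integrable in $M$. Hence $\e W^m\to\e\zeta_{\ell+1}^m$. Next,
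$$
\theta(u):=\e\bigl(1-\exp(-ue^{\tau/m})\bigr)=u^m\int_0^\infty\frac{e^{-s}\,ds}{u^m+s^m}.
$$
With $c_m=\int_0^\infty e^{-s}s^{-m}ds$, we have $\theta(u)\leq c_mu^m$, and $\theta(u)\sim c_mu^m$ as $u\to0$. Therefore, for $s>0$,
$$
\e\exp\bigl(-se^{-\Lambda_\ell(y)}Z_\ell(y)\bigr)=\bigl(1-\e\theta(sM^{-1/m}W)\bigr)^M\longrightarrow\exp\bigl(-c_ms^m\e\zeta_{\ell+1}^m\bigr).
$$
The limit is the Laplace transform of a positive $m$-stable variable $\zeta_\ell$. The left-hand side is at least $1-Cc_ms^m$. Taking $s=1/u$ gives $\mathbb P(e^{-\Lambda_\ell(y)}Z_\ell(y)>u)\leq C'u^{-m}$, which completes the induction.

Let $A_M$ and $B_M$ be the two sums in the statement, multiplied by $\prod_\ell M^{-1/m_\ell}$. By the claim, $\log A_M$ converges in law to $\log\zeta_1+\Lambda_1(X_0)$. By the claim with all $K_\ell=0$, $\log B_M$ converges in law to $\log\zeta_1+\log|S|$. Both limits are integrable. The ratio $A_M/B_M$ is an average of $e^{X(x,\alpha)}$ with weights independent of $X$. By Jensen's inequality, $\e(A_M/B_M)^{\pm1}$ is bounded, so $\log A_M-\log B_M$ is uniformly integrable. Passing to subsequences along which $(\log A_M,\log B_M)$ converges in law proves the lemma.
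\end{proof}

\section{Proof of Main Results}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
Let $K=\lambda_0K_0+\lambda_1K_1$ be a convex combination in $\cK$, and let $X,X_0,X_1$ be the corresponding processes. By Lemma \ref{approx}, we may assume that $K_0$ and $K_1$ have the finite rank form given there.

In case (A), apply Lemma \ref{mix} with $\nu=\mu$, $a=0$, $H_j=X_j$ and $r_j=e^{X_j}/\int e^{X_j}d\mu$. By invariance and transitivity, $\e r_j(x)$ does not depend on $x$, so it equals one. Then \eqref{mixeq} reads $F(K)\geq\lambda_0F(K_0)+\lambda_1F(K_1)$.

In case (B), the averaged Gibbs measure depends on the covariance. We will hide this dependence by adding a strong random linear field. After an affine change of variables, which preserves stationarity, $\mu$ has the standard Gaussian density $\phi$. For a function $\psi$, write $G[\psi]=e^\psi\phi/\int e^\psi\phi$. The density $\pi_j=\e G[X_j]$ is even, since $X_j(-\,\cdot)$ has the law of $X_j$. By Jensen's inequality,
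\begin{align}\label{tail}
\pi_j(u)\leq\phi(u)\,\e\exp\Bigl(X_j(u)-\int X_j\,d\mu\Bigr)\leq C\phi(u).
\end{align}
Let $U_j$ have density $\pi_j$, and put $s_j=\e|U_j|^2$. For $T\geq2$, let $z$ have law $N(0,TI)$, with $z,U_0,U_1$ independent of each other and of the processes. Let $\nu$ be the law of $z+U_0+U_1$, with density $f$. This density is bounded, and $\log f(x)\geq-C_T(1+|x|^2)$ by Jensen's inequality. Hence $a=\log(\phi/f)$ belongs to $L^1(\nu)$. Put $c=\frac m2\log(2\pi)+\int f\log f$.

We apply Lemma \ref{mix} with this $a$ and with $H_j(x)=z\cdot x+X_j(x)$. Then $H$ has the law of $z\cdot x+X(x)$. Completing the square and using stationarity,
$$
\e\log\int e^{z\cdot x+X(x)}\phi(x)\,dx=\frac{mT}2+F(K).
$$
Also $-\int a\,d\nu=(mT+s_0+s_1)/2+c$. So the left-hand side of \eqref{mixeq} equals
\begin{align}\label{left}
F(K)+mT+\frac{s_0+s_1}2+c.
\end{align}

To construct $r_0$, we use Talagrand's inequality \cite{T96}: the squared quadratic Wasserstein distance from a probability measure to $N(0,TI)$ is at most $2T$ times its relative entropy with respect to $N(0,TI)$. Relative entropy is at most the chi-square divergence. For the law of $z+U_1$, the latter equals
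$$
\e\exp(U_1\cdot U_1'/T)-1=\e\cosh(U_1\cdot U_1'/T)-1=O(T^{-2}),
$$
where $U_1'$ is an independent copy of $U_1$, and we used evenness and \eqref{tail}. Thus we can couple $z$ with a vector $z'$ that has the law of $z+U_1$, so that $\e|z-z'|^2=O(1/T)$. Take the pair $(z,z')$ independent of $X_0$, and define
$$
r_0(x)=\frac{G[X_0(z'+\cdot)](x-z')}{f(x)}.
$$
Given $(z,z')$, the process $X_0(z'+\cdot)$ has the law of $X_0$. The numerator therefore has mean $\e\pi_0(x-z')=f(x)$, and \eqref{marginal} holds. Substituting $x=z'+u$ and using $\e U_0=0$, we find
$$
\e\int(H_0-\log r_0)r_0\,d\nu=\e z\cdot z'+F(K_0)+\frac{s_0}2+c.
$$
Since $2\e z\cdot z'=2mT+s_1-\e|z-z'|^2$, this equals
$$
F(K_0)+mT+\frac{s_0+s_1}2+c-O(1/T).
$$
Construct $r_1$ in the same way, with the indices exchanged. Comparing with \eqref{left} gives $F(K)\geq\lambda_0F(K_0)+\lambda_1F(K_1)-O(1/T)$, and we let $T\to\infty$.
\end{proof}

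\begin{proof}[\bf Proof of Theorem \ref{thm2}]
Concavity is part of Proposition \ref{second}. By the same proposition,
$$
F(K,h)\geq\Psi(\mu,K)+\int h\,d\mu,
$$
with equality exactly when $\mu=\e G$. It remains to study the minimum over $\rho$.

Fix $\mu$ and $K$. By definition, every $\rho\in\Pi(\mu)$ satisfies
\begin{align}\label{young}
\Gamma(\rho)+\frac14\int D_K\,d\rho\geq\Psi(\mu,K),
\end{align}
with equality exactly when $K$ attains the supremum defining $\Gamma(\rho)$. Let $a$ be optimal for $\Psi(\mu,K)$, and let $\rho_*\in\Pi(\mu)$ be the law of two replicas for $(K,a)$. For another covariance $K'$, put $K_t=K+t(K'-K)$. By concavity, for $0<t\leq1$,
$$
\Psi(\mu,K')-\Psi(\mu,K)\leq\frac{\Psi(\mu,K_t)-\Psi(\mu,K)}t\leq\frac{F(K_t,a)-F(K,a)}t.
$$
By \eqref{first}, the right-hand side tends to $\frac14\int(D_{K'}-D_K)\,d\rho_*$ as $t\to0$. So equality holds in \eqref{young} for $\rho_*$, and \eqref{legendre} follows. When $\mu=\e G$, we may take $a=h$, which gives $\rho_*=\e G^{\otimes2}$.

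Suppose that $K$ is positive definite and that $\rho$ also gives equality in \eqref{young}. As $\Psi(\mu,\cdot)$ is differentiable at $K$, we get $\int D_V\,d\rho=\int D_V\,d\rho_*$ for every symmetric $V$. The matrices $D_V$ are all the symmetric matrices with zero diagonal. Hence $\rho=\rho_*$ off the diagonal, and the common marginals give equality on the diagonal.

Finally, let $(K,h)$ and $(K',h')$ have the same two-replica law $\rho$, with $K,K'$ positive definite. Both matrices attain the supremum defining $\Gamma(\rho)$, so $\Psi(\mu,\cdot)$ is affine on the segment between them. For $V=K'-K$, \eqref{strict} forces $\bar V=0$. Since $D_V=D_{\bar V}$, we obtain $D_K=D_{K'}$. Then $F(K,\cdot)=F(K',\cdot)$, and the uniqueness in Proposition \ref{second} shows that $h-h'$ is constant.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm3}]
By continuity, we may assume that $0<m_1<\cdots<m_k<1$. Consider \eqref{tree} on the finite set $S\times\{1,\ldots,M\}^k$. The logistic law is centered and has a positive smooth log-concave density, so Proposition \ref{second} applies to $\eta$. The covariance $K$ of $X(x,\alpha)$ is linear in $(K_0,\ldots,K_k)$.

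The product of the given group with the automorphism group of the rooted tree acts transitively and preserves the laws of $X$ and $\eta$. Thus $\e G$ is the uniform measure $\mu$ when $a=0$, and $F_\eta(K,0)=\Psi_\eta(\mu,K)$. This is concave in $(K_0,\ldots,K_k)$. By Lemma \ref{cascade}, $\e\Lambda_1(X_0)$ is a pointwise limit of concave functions.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop1}]
Let $K,K'$ be the two covariances. For a nonnegative combination $K''$ of them, let $\mathcal E(K'')$ be the expected maximum of the corresponding continuous process. Since $\mu$ has full support, monotone convergence gives $\mathcal E(K'')=\lim_{\beta\to\infty}F(\beta^2K'')/\beta$. So $\mathcal E$ is concave, and it is homogeneous of degree $1/2$.

Put $u=\mathcal E(K)$ and $u'=\mathcal E(K')$. If one of them vanishes, the claim follows from Jensen's inequality. Otherwise $(K+K')/(u^2+u'^2)$ is a convex combination of $K/u^2$ and $K'/u'^2$, and $\mathcal E$ equals one at both of these. Therefore $\mathcal E(K+K')^2\geq u^2+u'^2$.
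\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop2}]
The function $P$ is concave by Theorem \ref{thm1}, and it is invariant under permutations of the sites. Averaging over permutations gives $P(t)\leq P(\bar t)$.

Write $\xi_t(s)=\sum_{p\leq N}c_p^2s^p$. Take $k$ independent copies of the system, on $n=kN$ sites in total. Their free energy per spin is still $P(t)$. Averaging their variances over permutations of the $n$ sites produces the covariance $n\sum_pc_p^2e_p(\sigma^1,\sigma^2)$, where $e_p$ is the average of $\sigma_A^1\sigma_A^2$ over sets $A$ of size $p$. Comparing sampling with and without replacement gives $|e_p-R_{1,2}^p|\leq p^2/n$. This covariance thus differs from $n\xi_t(R_{1,2})$ by at most $\sum_pp^2c_p^2$, which does not depend on $k$. By \eqref{lip} and \eqref{parisi}, letting $k\to\infty$ yields $P(t)\leq\cP(\xi_t)$. The same bound applies to $\bar t$, since $\xi_{\bar t}=\xi_t$.

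For \eqref{graph}, put variance $\beta^2$ on each edge. The left-hand side of \eqref{graph} is at most $N\beta^{-1}\cP(\beta^2|E|s^2/N)$, and we let $\beta\to\infty$.

For the last assertion, work on $(\mathbb Z/L\mathbb Z)^{d+1}$. Let $t^i$ give variance zero to the edges in direction $i$, and $\beta^2/(2d)$ to all other edges. This system consists of $L$ independent copies of the $d$-dimensional model. The average of $t^1,\ldots,t^{d+1}$ gives variance $\beta^2/(2(d+1))$ to every edge. Concavity completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop3}]
Gaussian integration by parts gives $p_N'(\beta)=\beta(1-q_N(\beta))$. We have $0\leq q_N\leq1$ because $K_N$ is a covariance. The derivative of $p_N$ in the variable $\beta^2$ is $(1-q_N)/2$, so $q_N$ is nondecreasing by Theorem \ref{thm1}. Since $p_N$ is convex in $\beta$, for $\beta<\beta'$ we get
$$
0\leq p_N'(\beta')-p_N'(\beta)\leq(\beta'-\beta)(1-q_N(\beta))\leq\beta'-\beta.
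$$
If $p_N\to p$, the Arzel\`a--Ascoli theorem shows that $p$ is differentiable and that $p_N'\to p'$ locally uniformly. The remaining assertions follow.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} P.~M. Aronow and P. Lopatto, Quantitative Parisi formulas and fluctuations in the Sherrington--Kirkpatrick model, arXiv:2609.09103 (2026).

\bibitem{AC} A. Auffinger and W.-K. Chen, The Legendre structure of the Parisi formula, \emph{Comm. Math. Phys.} 348 (2016).

\bibitem{BC} E. Bates and S. Chatterjee, Localization in Gaussian disordered systems at low temperature, \emph{Ann. Probab.} 48 (2020).

\bibitem{BL} H.~J. Brascamp and E.~H. Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation, \emph{J. Funct. Anal.} 22 (1976).

\bibitem{C} H.-B. Chen, Free energy of spherical vector spin glasses, arXiv:2611.00710 (2026).

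\bibitem{CHI} H.-B. Chen, F.-H. Ho and V. Issa, Free energy of non-convex vector spin glasses, arXiv:2610.18744 (2026).

\bibitem{CIM} H.-B. Chen, V. Issa and J.-C. Mourrat, Free energy of non-convex multi-species spin glasses with centered Ising spins, arXiv:2606.16636 (2026).

\bibitem{CUV} P. Contucci, F. Unguendoli and C. Vernia, Lack of monotonicity in spin glass correlation functions, \emph{J. Phys. A} 41 (2008).

\bibitem{CE} D. Cordero-Erausquin, On matrix-valued log-concavity and related Pr\'ekopa and Brascamp--Lieb inequalities, \emph{Adv. Math.} 351 (2019).

\bibitem{G} F. Guerra, Broken replica symmetry bounds in the mean field spin glass model, \emph{Comm. Math. Phys.} 233 (2003).

\bibitem{vH} R. van Handel, On the subgaussian comparison theorem, preprint (2025).

\bibitem{Ho1} F.-H. Ho, A concavity theorem for the Parisi PDE, arXiv:2606.15432 (2026).

\bibitem{Ho2} F.-H. Ho, Convergence of the free energy of vector spin glasses with non-convex interactions, arXiv:2609.39307 (2026).

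\bibitem{MP} M.~B. Marcus and G. Pisier, \emph{Random Fourier Series with Applications to Harmonic Analysis}, Ann. of Math. Studies 101, Princeton University Press (1981).

\bibitem{MX} E. Milman and B. Xu, Standard bubbles (and other M\"obius-flat partitions) on model spaces are stable, preprint (2025).

\bibitem{P} D. Panchenko, The Parisi formula for mixed $p$-spin models, \emph{Ann. Probab.} 42 (2014).

\bibitem{Pa} G. Parisi, Infinite number of order parameters for spin-glasses, \emph{Phys. Rev. Lett.} 43 (1979).

\bibitem{T96} M. Talagrand, Transportation cost for Gaussian and other product measures, \emph{Geom. Funct. Anal.} 6 (1996).

\bibitem{T06} M. Talagrand, The Parisi formula, \emph{Ann. of Math.} 163 (2006).

\end{thebibliography}

\end{document}
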